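\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\Delta}
\newcommand{\one}{\mathbf 1}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Spectral averaging and the Brown measure]{Spectral averaging and convergence to the Brown measure for arbitrary polynomials in random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize
{\bf Abstract.} Let $Q$ be a noncommutative polynomial with matrix coefficients, evaluated at independent $N\times N$ random matrices and their adjoints. The matrices may be Haar unitary, Haar orthogonal, Gaussian (GUE, GOE, Ginibre), or more general Wigner or independent-entry matrices whose entries have densities. We prove that the eigenvalue distribution of $Q$ converges almost surely to the Brown measure of its free limit. There is no restriction on the degree or the form of $Q$. The proof rests on a Wegner estimate for self-adjoint polynomials which holds at all scales and, for Haar and Gaussian matrices, has the optimal dependence on $N$.

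\medskip
\begin{center}
{\bf\large Moyennes spectrales et convergence vers la mesure de Brown}
\end{center}

{\bf R\'esum\'e.} Nous montrons que la loi empirique des valeurs propres d'un polyn\^ome non commutatif quelconque en des matrices al\'eatoires ind\'ependantes (de Haar, gaussiennes, ou \`a coefficients ayant une densit\'e) converge presque s\^urement vers la mesure de Brown de sa limite libre.
}

\medskip
\begin{center}
{\bf\large Version fran\c caise abr\'eg\'ee}
\end{center}

Le th\'eor\`eme de Voiculescu d\'ecrit les valeurs singuli\`eres d'un polyn\^ome en de grandes matrices al\'eatoires. Pour en d\'eduire le comportement des valeurs propres, il faut contr\^oler les tr\`es petites valeurs singuli\`eres. Nous y parvenons en d\'erivant le long de chemins de rang born\'e, puis en appliquant l'in\'egalit\'e de \L ojasiewicz dans un sous-espace dont la dimension ne d\'epend pas de $N$.

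\medskip
{\bf Th\'eor\`eme.} {\it Pour les mod\`eles d\'ecrits aux \S\S\,2 et 4 et pour tout polyn\^ome $Q$, la loi empirique des valeurs propres de $Q(X^N)$ converge presque s\^urement vers la mesure de Brown de $Q(x)$.}

\begin{center}
------------------------------
\end{center}

\section{\bf Introduction}

Voiculescu \cite{Vo} discovered that independent Gaussian or Haar distributed matrices $X^N=(X_1,\dots,X_n)$ behave, as their size $N$ grows, like a free family $x=(x_1,\dots,x_n)$ in a von Neumann algebra with a tracial state $\tau$. His theorem gives the limiting eigenvalue distribution of every self-adjoint polynomial in these matrices. For a polynomial $Q$ that is not self-adjoint, the natural candidate for the limit is the measure introduced by Brown \cite{Br},
\begin{equation}\label{brown}
\mu_{Q(x)}=\frac1{2\pi}\,\nabla_z^2\,\tau\big(\log|Q(x)-z|\big),
\end{equation}
where the Laplacian is taken in the sense of distributions on $\C$.

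It has been conjectured that the eigenvalue distribution of $Q(X^N)$ converges to \eqref{brown} for every $Q$; see \cite{Sp} and \cite{BSS}. Convergence of moments does not suffice, because the logarithm is singular at $0$. As has been understood since the work of Girko \cite{Gi}, one has to bound the small singular values of $Q(X^N)-z$ from below. We refer to \cite{BC} for a survey.

Such bounds have been found one model at a time. The circular law was completed by Tao and Vu \cite{TV}, and products of elliptic matrices were treated in \cite{ORSV}. Basak and Dembo \cite{BD} handled sums of Haar matrices, building on \cite{GKZ} and \cite{RV}. \'Sniady \cite{Sn} obtained convergence in general after adding a small Ginibre matrix to $Q(X^N)$ itself. Cook, Guionnet and Husson \cite{CGH} proved the conjecture for quadratic polynomials, without adjoints, in complex Ginibre matrices. We understand that Han \cite{Ha} has recently removed the restriction on the degree, still without adjoints, for complex matrices with independent entries having a density. We have not been able to consult that preprint, and we claim no priority in that case. To our knowledge the conjecture has remained open for general polynomials in GUE matrices, in Haar unitary matrices, and in Ginibre matrices together with their adjoints.

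This note proves it in all these cases (Theorem \ref{main}). We allow matrix coefficients, real ensembles, mixtures of different ensembles, and non-Gaussian entries with densities. Our second result is a Wegner estimate for an arbitrary self-adjoint polynomial in Gaussian and Haar matrices (Theorem \ref{wegner}). It bounds the mean density of eigenvalues, uniformly in $N$, by an integrable function with finitely many singularities. Related earlier results are the Wegner estimates for linear Gaussian models in \cite{APSSS} and the regularity theorems for the free limit in \cite{SS} and \cite{BM}.

The proof has two ingredients. The first comes from the treatment of the trace formula by Malamud, Neidhardt and Peller \cite{MNP}, which goes back to Birman and Solomyak \cite{BS}. Differentiating along a path of operators $P_t$ with (semi-)spectral measures $E_t$ produces the measures $\D\mapsto\trace(P_t'E_t(\D))$. Each of them may be singular, but their integral over $t$ is absolutely continuous, with a spectral shift function as its density. We apply this idea to paths that preserve the law of $X^N$, and we take absolute values before integrating. The spectral shift function then becomes an unsigned number of crossings, which is bounded independently of $N$. The outcome is a Wegner estimate in which every eigenvalue is weighted by the length of its gradient.

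The second ingredient removes the weight. The gradient of an eigenvalue is determined by a subspace of bounded dimension, so the classical \L ojasiewicz inequality bounds it from below with constants independent of $N$.

Several devices are borrowed. Counting zeros along a Gaussian rotation is taken from Kane \cite{Ka}. Compression to the span of short words applied to a vector is standard in noncommutative real algebraic geometry \cite{HM}. The strategy is also related to estimates of condition numbers by volumes of tubes \cite{BCL}.

\section{\bf Differentiation along paths and a weighted estimate for the eigenvalues}

Fix $n$. To each $j\le n$ we assign a {\it type}, that is, one of six families $\M_j(N)$ of $N\times N$ matrices. The four {\it linear types} are the real vector spaces of all complex, all real, Hermitian, and real symmetric matrices. The two {\it compact types} are $U(N)$ and $O(N)$. Put $\M(N)=\prod_j\M_j(N)$.

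We write $\E_j(N)$ for $\M_j(N)$ in the linear case and for its Lie algebra in the compact case. It carries the inner product $\langle Y,Z\rangle=\operatorname{Re}\trace YZ^*$, with norm $\|\cdot\|_2$. For a linear type, $\{B_\alpha\}$ is the standard orthonormal basis. Each $B_\alpha$ is supported on one entry or on two symmetric entries.

A {\it polynomial} is a finite sum $Q=\sum_wC_w\otimes w$, where the $C_w$ are complex $d\times d$ matrices and the $w$ are words of length at most $\ell$ in $n$ letters and their adjoints. For $X\in\M(N)$, the matrix $Q(X)$ acts on $\C^d\otimes\C^N$. The polynomial is {\it self-adjoint} if $C_{w^*}=C_w^*$ for all $w$.

\medskip
{\bf The random model.} For $N\ge2$, let $X=X^N\in\M(N)$ have independent components. A component of compact type is Haar distributed. A component of linear type is
\[
X_j=A_j+N^{-1/2}\sum_\alpha\xi_{j\alpha}B_\alpha .
\]
Here $A_j\in\E_j(N)$ is deterministic and $\sup_N\|A_j\|<\infty$; the main case is $A_j=0$. The $\xi_{j\alpha}$ are independent real variables of mean $0$ and variance $1$. For each $q$, their $q$th absolute moments are bounded uniformly in $j,\alpha,N$. They have densities bounded by $N^\kappa$ for some fixed $\kappa\ge0$.

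We call the model {\it Gaussian} if all the $\xi_{j\alpha}$ are standard normal. This includes the case in which all types are compact. We write $\hat X$ for the Gaussian model with the same types and the same $A_j$ as $X$.

There is $K\ge1$ such that the event $\Omega=\{\max_j\|X_j\|\le K\}$ satisfies
\begin{equation}\label{norm}
\Pb(\Omega^c)\le CN^{-2};\qquad\text{moreover,}\quad\sup_N\Ex\|X_j\|^q<\infty\quad\text{for all }q.
\end{equation}
These standard bounds follow by truncating the $\xi_{j\alpha}$ at $N^{1/4}$ and using the inequalities of Lata\l a \cite{La} and Talagrand \cite{Ta}. They use only independence, centering and the moment bounds. We choose the same $K$ for $X$ and $\hat X$. Constants $c,C>0$ may depend on the polynomial and the model, but never on $N$.

\medskip

Let $P$ be a self-adjoint polynomial. For $Z\in\E_j(N)$, let $D_{j,Z}P(X)$ be the derivative of $P$ at $t=0$ when $X_j$ is replaced by $X_j+tZ$ (linear type) or by $e^{tZ}X_j$ (compact type). For a unit vector $e$, define $J_j(X,e)\in\E_j(N)$ by
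\[
\langle J_j(X,e),Z\rangle=\big(D_{j,Z}P(X)e,e\big),
\]
and put $|J(X,e)|^2=\sum_j\|J_j(X,e)\|_2^2$. For an eigenvalue $\lambda$ of $P(X)$, let
\[
\gamma(X,\lambda)=\min\big\{|J(X,e)|:\ P(X)e=\lambda e,\ \|e\|=1\big\}.
\]
Denote the eigenprojections of $P(X)$ by $E_\lambda$, and define a measure on $\R$ by
\[
\nu_{X,j,Z}(\D)=\sum_{\lambda\in\D}\big\|E_\lambda\,D_{j,Z}P(X)\,E_\lambda\big\|_1,
\]
where $\|\cdot\|_1$ is the trace norm. The trace norm dominates the sum of the moduli of the diagonal entries. Hence, for every orthonormal eigenbasis $\{e_i\}$ of $P(X)$ with eigenvalues $\lambda_i$,
\begin{equation}\label{diag}
\nu_{X,j,Z}(\D)\ge\sum_{\lambda_i\in\D}|\langle J_j(X,e_i),Z\rangle|.
\end{equation}

\begin{lem}\label{path}
Let $X(t)$, $t\in I$, be a path in $\M(N)$ along which only $X_j$ varies. Suppose that either $I=\R$ and $X_j(t)=Y_0+tY_1$, or $I=[0,2\pi)$ and $X_j(t)=Y_0+Y_1\cos t+Y_2\sin t$. Suppose also that the ranges of all the matrices $X_j(t)-X_j(0)$ and of their adjoints lie in one subspace $L$ with $\dim L\le5$. Let $Z(t)\in\E_j(N)$ be the velocity of the path. Then
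\[
\int_I\nu_{X(t),j,Z(t)}(\D)\,dt\le C|\D|
\]
for every Borel set $\D\subset\R$, where $C$ depends only on $P$.
\end{lem}

\begin{proof}
Put $P_t=P(X(t))$. For a word $y_1\cdots y_m$, the increment between times $0$ and $t$ is
\[
\sum_r y_1(0)\cdots y_{r-1}(0)\,\big(y_r(t)-y_r(0)\big)\,y_{r+1}(t)\cdots y_m(t).
\]
So the range of $P_t-P_0$ lies in $\C^d\otimes\sum_uu(X(0))L$, where $u$ runs over the prefixes of the words of $P$. This space does not depend on $t$, and its dimension is at most a number $k$ depending only on $P$.

In a suitable orthonormal basis, at most $k$ rows of $P_t$ therefore depend on $t$. Thus $\det(P_t-s)$ is a polynomial or a trigonometric polynomial in $t$ of degree at most $k\ell$. If $s$ is not an eigenvalue of $P_0$, it does not vanish identically. It then has at most $2k\ell$ zeros in $I$, counted with multiplicity.

By Rellich's theorem \cite[Ch.~II, \S\,6]{Kato}, $P_t$ has real analytic eigenvalues $\lambda_i(t)$ and real analytic orthonormal eigenvectors $e_i(t)$. Differentiating $P_te_i=\lambda_ie_i$ gives $(P_t'e_i,e_h)=\lambda_i'\delta_{ih}$ whenever $\lambda_i(t)=\lambda_h(t)$. Consequently $\nu_{X(t),j,Z(t)}(\D)=\sum_i|\lambda_i'(t)|\one_\D(\lambda_i(t))$. By the change of variables formula, its integral over $I$ equals
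\[
\int_\D\#\{(i,t):\ t\in I,\ \lambda_i(t)=s\}\,ds.
\]
Since $\det(P_t-s)=\prod_i(\lambda_i(t)-s)$, the integrand is at most $2k\ell$ for all but finitely many $s$.
\end{proof}

\begin{thm}\label{weighted}
Let $\lambda_i$ be the eigenvalues of $P(X)$, counted with multiplicity. For the Gaussian model and every Borel set $\D$,
\[
\Ex\sum_{\lambda_i\in\D}\gamma(X,\lambda_i)\le CN|\D|.
\]
For the general model, the same bound holds with $N^{\kappa+3}$ in place of $N$.
\end{thm}

\begin{proof}
Consider first the Gaussian model. For each $j$ we construct a random $Z\in\E_j(N)$, independent of $X$, such that
\begin{equation}\label{two}
\Ex\,\nu_{X,j,Z}(\D)\le C|\D|
\qquad\text{and}\qquad
\Ex|\langle J,Z\rangle|\ge\frac cN\|J\|_2\quad\text{for all }J\in\E_j(N).
\end{equation}
Given this, we average \eqref{diag} over $Z$ with $X$ fixed, sum over $j$, and take the expectation over $X$. This proves the theorem.

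For the first bound in \eqref{two}, it suffices to find a random path on $[0,2\pi)$ as in Lemma \ref{path} such that $(X(t),Z(t))$ has the law of $(X,Z)$ for every $t$. For the second, we use the equivalence of the $L^1$ and $L^2$ norms of Gaussian polynomials of degree at most two.

{\it The type $U(N)$.} Let $g$ be a standard complex Gaussian vector, $v=g/\|g\|$, and $Z={\rm i}vv^*$. The path
\[
e^{tZ}X_j=\big(I+(e^{{\rm i}t}-1)vv^*\big)X_j
\]
has the required properties, with $L$ spanned by $v$ and $X_j^*v$. Write $J={\rm i}H$ with $H$ Hermitian. Since $v$ and $\|g\|$ are independent and $\Ex(Hg,g)^2\ge\|H\|_2^2$,
\[
N\,\Ex|\langle J,Z\rangle|=\Ex|(Hg,g)|\ge c\|J\|_2 .
\]

{\it The type $O(N)$.} Let $v,w$ be obtained by orthonormalizing independent standard real Gaussian vectors $g,h$, and put $Z=vw^T-wv^T$. Then $e^{tZ}=I+Z\sin t+Z^2(1-\cos t)$. We use the path $e^{tZ}X_j$, with $L$ spanned by $v,w,X_j^*v,X_j^*w$. We have $gh^T-hg^T=rZ$, where $r>0$ is independent of $Z$ and $\Ex r\le N$. Hence
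\[
N\,\Ex|\langle J,Z\rangle|\ge2\,\Ex|(Jh,g)|\ge c\|J\|_2 .
\]

{\it The linear types.} Let $\F$ be $\R$ for the real types and $\C$ for the complex ones. Let $g$ be a standard Gaussian vector in $\F^N$ and $v=g/\|g\|$. The map
\[
\Pi Y=Y-(I-vv^*)Y(I-vv^*)
\]
is an orthogonal projection on $\E_j(N)$. The range of $\Pi Y$ lies in the span of $v$ and $Yv$, and $(\Pi Y)v=Yv$. Let $W=X_j-A_j$ and let $W'$ be an independent copy of $W$. Put $Z=\Pi W'$ and
\[
X_j(t)=A_j+(W-\Pi W)+\cos t\;\Pi W+\sin t\;\Pi W'.
\]
The velocity is $Z(t)=-\sin t\;\Pi W+\cos t\;\Pi W'$. By rotation invariance of the Gaussian measure, $(X(t),Z(t))$ has the law of $(X,Z)$. We take for $L$ the span of $v,Wv,W^*v,W'v,W'^*v$.

Given $v$, the variable $\langle J,Z\rangle$ is centered normal with variance $\|\Pi J\|_2^2/N\ge\|Jv\|^2/N$. Moreover,
\[
\sqrt N\,\Ex\|Jv\|\ge\Ex\|Jg\|\ge c\|J\|_2,
\]
because $\Ex\|Jg\|^4\le3(\Ex\|Jg\|^2)^2$. This proves \eqref{two}.

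\smallskip
In the general model only the linear types need a different argument. Condition on everything except $t=N^{-1/2}\xi_{j\alpha}$, which has a density bounded by $N^{\kappa+1/2}$. Lemma \ref{path} with $I=\R$ gives
\[
\Ex\,\nu_{X,j,B_\alpha}(\D)\le CN^{\kappa+1/2}|\D|.
\]
Now sum over the at most $2N^2$ indices $\alpha$, and use \eqref{diag} together with $\sum_\alpha|\langle J,B_\alpha\rangle|\ge\|J\|_2$.
\end{proof}

\section{\bf A gradient inequality for matrices of arbitrary size}

We use the inequality of \L ojasiewicz \cite{Lo} in the following form. If $\Phi$ is a real analytic function on a real analytic Riemannian manifold, then every point $p$ has a neighborhood on which
\[
|\nabla\Phi|\ge c\,|\Phi-\Phi(p)|^\theta
\]
for some $c>0$ and $\theta\in(0,1)$. Cover a compact set by finitely many such neighborhoods, chosen so small that $|\Phi-\Phi(p)|\le1$ on each. We obtain a finite set $\Lambda\subset\R$ and constants $c>0$, $\theta\in(0,1)$ such that, on this compact set,
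\begin{equation}\label{loj}
|\nabla\Phi|\ge c\,\dist(\Phi,\Lambda)^\theta .
\end{equation}

\begin{thm}\label{grad}
Let $P$ be a self-adjoint polynomial and $K\ge1$. There exist a finite set $\Lambda\subset\R$ and constants $c>0$, $\theta\in(0,1)$ such that
\[
\gamma(X,\lambda)\ge c\,\dist(\lambda,\Lambda)^\theta
\]
for every $N$, every $X\in\M(N)$ with $\max_j\|X_j\|\le K$, and every eigenvalue $\lambda$ of $P(X)$.
\end{thm}

\begin{proof}
Let $e=(e^1,\dots,e^d)\in(\C^N)^d$ be a unit eigenvector for $\lambda$. Let $\K$ be the complex span of the vectors $w(X)e^k$ and their complex conjugates, where $k\le d$ and $w$ runs over all words of length at most $\ell$, including the empty word. Then $m=\dim\K$ is at most a number $m_0$ depending only on $n,d,\ell$. Since $\K$ is invariant under conjugation, we can identify it with $\C^m$ by means of a real orthonormal basis.

We define $\tilde X\in\M(m)$ as follows. For a linear type, $\tilde X_j$ is the compression of $X_j$ to $\K$. For a compact type, $X_j$ maps $\K\cap X_j^{-1}\K$ isometrically onto $\K\cap X_j\K$, and $\tilde X_j$ is any extension of this map to a unitary operator on $\K$. If $X_j$ is real, both subspaces are invariant under conjugation, and we choose a real extension.

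In every case $\|\tilde X_j\|\le K$. Also, $\tilde X_jf=X_jf$ whenever $f$ and $X_jf$ belong to $\K$, and the same holds for the adjoints. By induction on the length of the word,
\begin{equation}\label{words}
w(\tilde X)e^k=w(X)e^k\qquad\text{for all words $w$ of length at most }\ell.
\end{equation}
In particular, $P(\tilde X)e=\lambda e$.

By the Leibniz rule, $(D_{j,Z}P(X)e,e)$ is a fixed linear combination of terms
\[
\big(Zu(X)e^k,u'(X)e^h\big)\qquad\text{and}\qquad\big(Z^*u(X)e^k,u'(X)e^h\big),
\]
where $u$ and $u'$ have length at most $\ell$. If $Z\in\E_j(m)$, its extension by zero belongs to $\E_j(N)$. So \eqref{words} gives $\langle J_j(\tilde X,e),Z\rangle=\langle J_j(X,e),Z\oplus0\rangle$, and therefore
\[
|J(\tilde X,e)|\le|J(X,e)|.
\]

Now consider $\Phi_m(Y,f)=(P(Y)f,f)$ on the product of $\M(m)$ and the unit sphere of $\C^{dm}$, with the invariant metrics on the compact factors. We have $\Phi_m(\tilde X,e)=\lambda$. Since $e$ is an eigenvector of $P(\tilde X)$, the gradient along the sphere vanishes at $(\tilde X,e)$. Hence $|\nabla\Phi_m(\tilde X,e)|=|J(\tilde X,e)|$.

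It remains to apply \eqref{loj} on the compact set $\{\max_j\|Y_j\|\le K\}$, simultaneously for the finitely many functions $\Phi_1,\dots,\Phi_{m_0}$.
\end{proof}

Theorems \ref{weighted} and \ref{grad} immediately give the Wegner estimate.

\begin{thm}\label{wegner}
For every self-adjoint polynomial $P$ there exist a finite set $\Lambda\subset\R$ and constants $C>0$, $\theta\in(0,1)$ with the following property. For the Gaussian model, every $N\ge2$ and every Borel set $\D\subset\R\setminus\Lambda$,
\[
\Ex\big[\one_\Omega\,\#\{i:\lambda_i(P(X))\in\D\}\big]\le CN\int_\D\frac{ds}{\dist(s,\Lambda)^{\theta}}.
\]
For the general model, the same bound holds with $N^{\kappa+3}$ in place of $N$.
\end{thm}

{\bf Remark.} If all types are compact, then $\Omega$ is the whole probability space. The factor $N$ cannot be improved. The singularities cannot be removed either: for a Haar unitary $U$, the mean eigenvalue distribution of $U+U^*$ is the arcsine law.

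\medskip

Let now $Q$ be an arbitrary polynomial, and let $s_k$, $1\le k\le dN$, be the singular values of $Q(X)$.

\begin{cor}\label{small}
There exist $\beta\in(0,1)$ and $C>0$ such that, for the Gaussian model and all $t>0$,
\[
\Ex\big[\one_\Omega\,\#\{k:0<s_k\le t\}\big]\le CNt^\beta .
\]
For the general model, the same bound holds with $N^{\kappa+3}$ in place of $N$.
\end{cor}

\begin{proof}
The self-adjoint polynomial
\begin{equation}\label{herm}
H=\begin{pmatrix}0&Q\\Q^*&0\end{pmatrix}
\end{equation}
has eigenvalues $\pm s_k$. Apply Theorem \ref{wegner} to $H$. We may add $0$ to $\Lambda$, and then $\dist(s,\Lambda)=s$ on some interval $(0,t_0]$. This gives the claim for $t\le t_0$, with $\beta=1-\theta$. For $t>t_0$ we use the trivial bound $dN$.
\end{proof}

\section{\bf The main result}

From now on we assume that the normalized traces of all words in the $A_j$ and their adjoints converge as $N\to\infty$. This is automatic if all $A_j=0$.

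By Voiculescu's theorem \cite{Vo} (see \cite{CS} for the real ensembles), the expected normalized traces of words in $\hat X$ converge to the moments of a family $x=(x_1,\dots,x_n)$. For a compact type, $x_j$ is a Haar unitary. For a linear type, $x_j=a_j+y_j$, where $(a_j)$ is the limit of $(A_j)$. The element $y_j$ is semicircular for the Hermitian and symmetric types and circular for the other two, with the corresponding variance. The family $(a_j)$, the $y_j$ and the Haar unitaries are free. We also write $\tau$ for the normalized trace on $d\times d$ matrices over this algebra.

Almost sure statements below hold for any coupling of the models with different $N$. We begin with determinants.

\begin{thm}\label{det}
Let $Q$ be a polynomial such that $Q(X^N)$ is almost surely invertible for all large $N$. Then $\tau(\log|Q(x)|)$ is finite, and almost surely
\[
\lim_{N\to\infty}\frac1{dN}\log|\det Q(X^N)|=\tau\big(\log|Q(x)|\big).
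\]
\end{thm}

\begin{proof}
Let $n_N(t)=\#\{k:s_k\le t\}$, and let $\sigma$ be the spectral distribution of $|Q(x)|$. Take $\beta$ so that Corollary \ref{small} holds for both $X$ and $\hat X$.

The function $\det Q$ is real analytic on $\M(N)$, and the law of $X$ charges every connected component of $\M(N)$. So $\det Q$ does not vanish identically on any component. Hence $Q(\hat X)$ is also almost surely invertible for large $N$.

\smallskip
{\it Step 1: comparison with the Gaussian model.} With $H$ as in \eqref{herm}, put $F(X)=\trace(H(X)-\zeta)^{-1}$, where $0<\eta=\im\zeta\le1$. We claim that
\begin{equation}\label{lind}
|\Ex F(X)-\Ex F(\hat X)|\le CN^{1/2}\eta^{-4}.
\end{equation}
This is Lindeberg's replacement argument, as in \cite{Ch}.

The $r$th derivative of $H(X)$ in $\xi_{j\alpha}$, $1\le r\le3$, is a sum of boundedly many products, each containing $r$ factors $N^{-1/2}B_\alpha$ or $N^{-1/2}B_\alpha^*$. Its trace norm is therefore at most $CN^{-r/2}(1+\|X\|)^\ell$, where $\|X\|=\max_j\|X_j\|$. It follows that the third derivative of $F$ in $\xi_{j\alpha}$ is at most $CN^{-3/2}\eta^{-4}(1+\|X\|)^{3\ell}$ in modulus.

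Replace the $\xi_{j\alpha}$ by normal variables one at a time, each time expanding $F$ to second order at $\xi_{j\alpha}=0$. The terms of order at most two have equal expectations. The moment bounds in \eqref{norm} apply to all the intermediate matrices, so each replacement costs at most $CN^{-3/2}\eta^{-4}$. There are at most $2nN^2$ replacements, which proves \eqref{lind}.

For fixed $\zeta$, \eqref{lind} and the convergence of the moments of $\hat X$ show that $\Ex n_N(t)/(dN)\to\sigma([0,t])$ at every continuity point $t$ of $\sigma$.

Next let $N^{-1/10}\le t\le1$ and $f_t(s)=t^2/(s^2+t^2)$. Then $n_N(t)\le\trace f_t(H(X))$, and the right-hand side equals $t\im F(X)$ with $\zeta={\rm i}t$. By Corollary \ref{small} for $\hat X$ and by \eqref{norm},
\[
\Ex\trace f_t(H(\hat X))\le CN\int_0^\infty|f_t'(s)|\,s^\beta\,ds+CN^{-1}\le CNt^\beta .
\]
The error from \eqref{lind} is $CN^{1/2}t^{-3}\le CNt^2$. Thus
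\begin{equation}\label{mean}
\Ex n_N(t)\le CNt^\beta,\qquad N^{-1/10}\le t\le1.
\end{equation}

\smallskip
{\it Step 2: concentration.} Each $X_j$ is a function of $N$ independent random objects, and changing one of them changes $X_j$ by a matrix of rank at most $2$. For a linear type, group the entries $(k,h)$ according to the value of $\max(k,h)$. For a compact type, write $X_j$ as a product of $N$ independent real or complex reflections, each differing from $I$ by rank at most one \cite{DS}.

Such a change alters $Q(X)$ by a matrix of bounded rank. By interlacing, it alters $n_N(t)$ by a bounded amount. McDiarmid's bounded differences inequality \cite{Mc} gives
\[
\Pb\big(|n_N(t)-\Ex n_N(t)|\ge N^{2/3}\big)\le2\exp(-cN^{1/3}).
\]
By the Borel--Cantelli lemma, the singular value distribution of $Q(X^N)$ converges weakly to $\sigma$ almost surely. Applying the same bound at dyadic values of $t$, together with \eqref{mean}, we find that almost surely, for all large $N$,
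\begin{equation}\label{meso}
n_N(t)\le CNt^\beta,\qquad N^{-1/10}\le t\le1.
\end{equation}
In particular, $\sigma([0,t))\le Ct^\beta$ for $t\le1$, so $\log t$ is $\sigma$-integrable.

\smallskip
{\it Step 3: the smallest singular values.} Put $b=(\kappa+5)/\beta$. By Corollary \ref{small} and \eqref{norm},
\[
\Pb\big(n_N(N^{-b})\ge1\big)\le CN^{-2}.
\]
So almost surely, for all large $N$, the event $\Omega$ occurs and all the $s_k$ lie in $(N^{-b},C]$.

For $0<\delta<1$ we have
\[
\log|\det Q(X^N)|=\sum_k\log\max(s_k,\delta)-\int_0^\delta n_N(t)\,\frac{dt}t .
\]
After division by $dN$, the sum tends to $\int\log\max(t,\delta)\,d\sigma(t)$. The integrand of the last term vanishes for $t\le N^{-b}$. Splitting the integral at $N^{-1/10}$ and using \eqref{meso}, we get
\[
0\le\frac1N\int_0^\delta n_N(t)\,\frac{dt}t\le CN^{-\beta/10}\log N+C\delta^\beta .
\]
Let $N\to\infty$ and then $\delta\to0$.
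\end{proof}

\begin{thm}\label{main}
Let $Q$ be an arbitrary polynomial, and let $z_1,\dots,z_{dN}$ be the eigenvalues of $Q(X^N)$, counted with algebraic multiplicity. Then almost surely
\[
\mu_N=\frac1{dN}\sum_{k=1}^{dN}\delta_{z_k}
\]
converges weakly to the Brown measure $\mu_{Q(x)}$.
\end{thm}

\begin{proof}
Each measure $\Ex\mu_N$ has at most countably many atoms. So for all $z$ outside a countable set, $Q(X^N)-z$ is almost surely invertible for every $N$. Apply Theorem \ref{det} to $Q-z$ and use Fubini's theorem. Almost surely,
\[
u_N(z)=\int\log|z-z'|\,d\mu_N(z')\longrightarrow\tau\big(\log|Q(x)-z|\big)
\]
for Lebesgue almost every $z$.

By \eqref{norm}, almost surely the $\mu_N$ are eventually supported in a fixed disk. Jensen's inequality then shows that the $u_N$ are bounded in $L^2$ on every compact set. Hence they converge in $L^1_{\rm loc}(\C)$. Taking Laplacians gives $\mu_N\to\mu_{Q(x)}$ in the sense of distributions, and therefore weakly.
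\end{proof}

{\bf Remark.} Theorem \ref{main} applies in particular to every polynomial in independent GUE matrices. It also applies to every square matrix over the group algebra of a free group, evaluated in a Haar random unitary or orthogonal representation. In the latter case, Theorem \ref{det} says that the normalized determinants converge to the Fuglede--Kadison determinant whenever the finite matrices are almost surely invertible.

\medskip

{\bf Remark.} Since the densities may be as large as $N^\kappa$, discrete entries are covered once they are smoothed at any polynomially small scale. Purely discrete entries and random permutation matrices are not covered by this proof. Arbitrary deterministic matrices cannot be admitted as additional variables: the nilpotent Jordan block has spectrum $\{0\}$, although it converges in moments to a Haar unitary.

\begin{thebibliography}{99}
\footnotesize

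\bibitem{APSSS} M. Aizenman, R. Peled, J. Schenker, M. Shamis, S. Sodin, {\it Matrix regularizing effects of Gaussian perturbations}, Commun. Contemp. Math. 19 (2017).

\bibitem{BM} M. Banna, T. Mai, {\it H\"older continuity of cumulative distribution functions for noncommutative polynomials under finite free Fisher information}, J. Funct. Anal. 279 (2020).

\bibitem{BD} A. Basak, A. Dembo, {\it Limiting spectral distribution of sums of unitary and orthogonal matrices}, Electron. Commun. Probab. 18 (2013).

\bibitem{BSS} S. Belinschi, P. \'Sniady, R. Speicher, {\it Eigenvalues of non-Hermitian random matrices and Brown measure of non-normal operators: Hermitian reduction and linearization method}, Linear Algebra Appl. 537 (2018).

\bibitem{BS} M.Sh. Birman, M.Z. Solomyak, {\it Remarks on the spectral shift function}, Zap. Nauchn. Sem. LOMI 27 (1972).

\bibitem{BC} C. Bordenave, D. Chafa\"\i, {\it Around the circular law}, Probab. Surv. 9 (2012).

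\bibitem{Br} L.G. Brown, {\it Lidskii's theorem in the type II case}, in: Geometric methods in operator algebras (Kyoto, 1983), Longman, 1986.

\bibitem{BCL} P. B\"urgisser, F. Cucker, M. Lotz, {\it The probability that a slightly perturbed numerical analysis problem is difficult}, Math. Comp. 77 (2008).

\bibitem{Ch} S. Chatterjee, {\it A generalization of the Lindeberg principle}, Ann. Probab. 34 (2006).

\bibitem{CS} B. Collins, P. \'Sniady, {\it Integration with respect to the Haar measure on unitary, orthogonal and symplectic group}, Comm. Math. Phys. 264 (2006).

\bibitem{CGH} N. Cook, A. Guionnet, J. Husson, {\it Spectrum and pseudospectrum for quadratic polynomials in Ginibre matrices}, Ann. Inst. Henri Poincar\'e Probab. Stat. 58 (2022).

\bibitem{DS} P. Diaconis, M. Shahshahani, {\it The subgroup algorithm for generating uniform random variables}, Probab. Engrg. Inform. Sci. 1 (1987).

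\bibitem{Gi} V.L. Girko, {\it The circular law}, Teor. Veroyatnost. i Primenen. 29 (1984).

\bibitem{GKZ} A. Guionnet, M. Krishnapur, O. Zeitouni, {\it The single ring theorem}, Ann. of Math. 174 (2011).

\bibitem{Ha} Y. Han, preprint on Brown measure convergence for polynomials in Ginibre matrices, 2026 (reference not verified).

\bibitem{HM} J.W. Helton, S. McCullough, {\it A Positivstellensatz for non-commutative polynomials}, Trans. Amer. Math. Soc. 356 (2004).

\bibitem{Ka} D.M. Kane, {\it The Gaussian surface area and noise sensitivity of degree-$d$ polynomial threshold functions}, Comput. Complexity 20 (2011).

\bibitem{Kato} T. Kato, {\it Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem{La} R. Lata\l a, {\it Some estimates of norms of random matrices}, Proc. Amer. Math. Soc. 133 (2005).

\bibitem{Lo} S. \L ojasiewicz, {\it Ensembles semi-analytiques}, IH\'ES notes, 1965.

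\bibitem{MNP} M. Malamud, H. Neidhardt, V. Peller, {\it A trace formula for functions of contractions and analytic operator Lipschitz functions}, C. R. Math. Acad. Sci. Paris 355 (2017).

\bibitem{Mc} C. McDiarmid, {\it On the method of bounded differences}, in: Surveys in combinatorics, Cambridge Univ. Press, 1989.

\bibitem{ORSV} S. O'Rourke, D. Renfrew, A. Soshnikov, V. Vu, {\it Products of independent elliptic random matrices}, J. Stat. Phys. 160 (2015).

\bibitem{RV} M. Rudelson, R. Vershynin, {\it Invertibility of random matrices: unitary and orthogonal perturbations}, J. Amer. Math. Soc. 27 (2014).

\bibitem{SS} D. Shlyakhtenko, P. Skoufranis, {\it Freely independent random variables with non-atomic distributions}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{Sn} P. \'Sniady, {\it Random regularization of Brown spectral measure}, J. Funct. Anal. 193 (2002).

\bibitem{Sp} R. Speicher, {\it Free probability and random matrices}, Proceedings of the ICM, Seoul, 2014.

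\bibitem{Ta} M. Talagrand, {\it Concentration of measure and isoperimetric inequalities in product spaces}, Publ. Math. IH\'ES 81 (1995).

\bibitem{TV} T. Tao, V. Vu, {\it Random matrices: universality of ESDs and the circular law}, with an appendix by M. Krishnapur, Ann. Probab. 38 (2010).

\bibitem{Vo} D. Voiculescu, {\it Limit laws for random matrices and free products}, Invent. Math. 104 (1991).

\end{thebibliography}

\end{document}
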